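\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\mdim}{{\rm mdim}}
\newcommand{\umdim}{\overline{\rm mdim}_M}
\newcommand{\bmdim}{\underline{\rm mdim}_M^B}
\newcommand{\rdim}{\underline{\rm rdim}}
\newcommand{\mrid}{\underline{\rm mrid}}

\begin{document}
\title{Positive mean dimension forces every ergodic system as a factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
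\begin{minipage}{120mm}
{\small {\bf Abstract.} We prove that if a homeomorphism of a compact metric space has positive mean dimension, then every ergodic measure-preserving system is a factor of one of its ergodic measures. No specification, mixing or marker property is assumed. The measure can be chosen so that its lower rate distortion dimension, and the lower Bowen metric mean dimension of its set of generic points, exceed any prescribed number below the mean dimension. Consequently, the double variational principle of Lindenstrauss and Tsukamoto holds with ergodic measures and lower limits.

~~~~~As applications, we show that the mean dimension vanishes as soon as one number of modulus one is an eigenvalue of no ergodic measure, and that a generic continuous function has a Cantor set of Birkhoff level sets whose metric mean dimensions exceed any prescribed number below a positive mean dimension.}
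\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

Throughout, $(X,d,f)$ is a topological dynamical system (TDS), that is, a homeomorphism $f$ of a compact metric space $(X,d)$. We write $M_f(X)$ for its invariant Borel probability measures and $M_f^e(X)$ for the ergodic ones. The set of generic points of $\mu\in M_f(X)$ is
$$G_\mu=\Big\{x\in X:\frac1n\sum_{i=0}^{n-1}\delta_{f^ix}\to\mu\Big\}.$$
By an \emph{ergodic system} we mean an invertible ergodic measure-preserving transformation of a standard probability space.

Positive topological entropy has a precise meaning in ergodic theory. By the variational principle and Sinai's theorem \cite{Sin64}, every Bernoulli shift of entropy less than $h_{top}(f)$ is a factor of $(X,\mu,f)$ for some $\mu\in M_f^e(X)$. For systems of infinite entropy, the basic topological invariant is the mean dimension $\mdim(X,f)$ of Gromov \cite{Gro99} and Lindenstrauss--Weiss \cite{LW00}. Its meaning in ergodic theory is much less clear. Every ergodic system has a uniquely ergodic model, and such a model has mean dimension zero. So, as pointed out in \cite{LT18}, no isomorphism invariant of a single measure can satisfy a variational principle for mean dimension.

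One response is to use quantities that depend on the metric. Lindenstrauss and Tsukamoto \cite{LT18,LT19} related mean dimension and metric mean dimension to rate distortion theory, and Gutman and \'Spiewak \cite{GS21} introduced the mean R\'enyi information dimension. A second response is to assume the specification property, which supplies invariant measures in abundance. Under it, every aperiodic ergodic system of entropy less than $h_{top}(f)$ is realized by an invariant measure \cite{QS16,Bur20,CM21}. Under the same assumption, Ji, Li and Yang \cite{JLY24} computed the metric mean dimensions of $G_\mu$ and of saturated sets, extending entropy formulae of Bowen \cite{Bow73} and Pfister--Sullivan \cite{PS07}. They also raised the problem of exchanging the supremum over measures with the limit $\epsilon\to0$.

Without specification, it is known that positive mean dimension requires infinite entropy and uncountably many ergodic measures \cite{SW91,LW00}. For minimal systems it also prevents $M_f^e(X)$ from being compact \cite{EN24}. These facts do not say which ergodic systems occur. This leads to the following.

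\noindent\emph{Questions:}
\begin{itemize}
\item[(1)] Which ergodic systems must appear in a TDS of positive mean dimension?
\item[(2)] Is the mean dimension visible, at all small scales at once, on the generic points of a single ergodic measure?
\end{itemize}

Call a TDS \emph{weakly universal} if every ergodic system is a factor of $(X,\mu,f)$ for some $\mu\in M_f^e(X)$. Our main result answers question (1).

\begin{thm}\label{thm:univ}
Every TDS of positive mean dimension is weakly universal.
\end{thm}

Thus positive entropy forces Bernoulli factors, while positive mean dimension forces all factors. The theorem applies in particular to minimal systems. It follows from a more precise statement, which also answers question (2). Let $\sigma$ be the shift on $\Sigma=(\{0,1\}^{\N})^{\Z}$. We denote by $\bmdim$, $\rdim$ and $\mrid$ the lower Bowen metric mean dimension, the lower rate distortion dimension and the lower mean R\'enyi information dimension.

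\begin{thm}\label{thm:dim}
Let $(X,d,f)$ be a TDS and $0\le r<\mdim(X,f)$. There is a Borel map $\pi:X\to\Sigma$ with $\pi\circ f=\sigma\circ\pi$ and the following property. For every $\nu\in M_\sigma^e(\Sigma)$ there is $\mu\in M_f^e(X)$ such that $\pi_*\mu=\nu$ and
$$\bmdim(f,G_\mu,d)>r,\qquad \mrid(\mu,d)\ge\rdim(\mu,d)>r.$$
\end{thm}

Recall that $(X,f)$ has the \emph{marker property} if for each $n$ there is an open set $U$ with $U\cap f^iU=\emptyset$ for $1\le i\le n$ and $\bigcup_{i\in\Z}f^iU=X$. Infinite minimal systems have this property.

\begin{thm}\label{thm:dvp}
Let $Q(\mu,d)$ be any one of $\bmdim(f,G_\mu,d)$, $\rdim(\mu,d)$ and $\mrid(\mu,d)$. For every TDS,
$$\mdim(X,f)\le\sup_{\mu\in M_f^e(X)}Q(\mu,d)\le\umdim(f,X,d).$$
If the system has the marker property, then
$$\mdim(X,f)=\min_{d'}\sup_{\mu\in M_f^e(X)}Q(\mu,d'),$$
where $d'$ ranges over the compatible metrics on $X$.
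\end{thm}

With $Q=\rdim$ and the supremum over all invariant measures, this is the double variational principle of \cite{LT19}. Yang \cite{Yan25} obtained a version with ergodic measures for upper limits in $\epsilon$, assuming finite mean dimension. For lower limits the ergodic decomposition gives no such reduction, since different components may be large at different scales.

Read in the contrapositive, Theorem \ref{thm:univ} gives criteria for zero mean dimension that involve only the isomorphism classes of the ergodic measures.

\begin{cro}\label{cor:zero}
A TDS has mean dimension zero in each of the following cases:
\begin{itemize}
\item[(1)] some complex number of modulus one is not an eigenvalue of $(X,\mu,f)$ for any $\mu\in M_f^e(X)$;
\item[(2)] the ergodic measures fall into fewer than $2^{\aleph_0}$ isomorphism classes;
\item[(3)] the Pinsker factor of every ergodic measure has discrete spectrum.
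\end{itemize}
\end{cro}

The proof uses the mean dimension of a family of observables twice, as a lower bound and as an upper bound. The lower bound lets an orbit take arbitrarily prescribed values at about $a$ coordinates per unit time, although we cannot choose these coordinates. The upper bound shows that, after a perturbation, no orbit meets a certain short interval at more than $b$ coordinates per unit time, where $b<2a$. A message written in that interval therefore holds a majority, and can be read off the orbit. The perturbation depends on time modulo some $p$. Taking $p$ prime lets us recover this clock from the orbit as well.

The two topological ingredients have well-known ancestors. Pushing a map onto a cubical skeleton is the classical step behind \cite[Theorem 4.2]{LW00}, and general position on long orbit segments is used in Lindenstrauss's proof of the small boundary property \cite{Lin99}.

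Section \ref{sec:pre} collects the definitions and two lemmas on approximation by polyhedra. Section \ref{sec:proof} contains the proofs of the three theorems. Section \ref{sec:app} treats zero mean dimension, level sets, a weak form of specification, and examples that show the limits of the results.

\section{Preliminaries}\label{sec:pre}

We use the supremum norm $\|\cdot\|$ for vectors and for vector-valued functions. For $s,t\in\R$, we write $s\equiv t$ if $s-t\in\Z$, and $|t|_\T$ for the distance from $t$ to $\Z$.

\subsection{Mean dimension and metric mean dimensions}

Put $d_n(x,y)=\max_{0\le i<n}d(f^ix,f^iy)$, and let $B_n(x,\epsilon)$ be the open $\epsilon$-ball of $d_n$ about $x$. Let ${\rm Widim}_\epsilon(X,d_n)$ be the least dimension of a compact polyhedron that receives a continuous map from $X$ whose fibres have $d_n$-diameter less than $\epsilon$. Then (see \cite{Coo15})
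$$\mdim(X,f)=\sup_{\epsilon>0}\lim_{n\to\infty}\frac1n{\rm Widim}_\epsilon(X,d_n).$$
If $r_n(\epsilon)$ is the least number of balls $B_n(x,\epsilon)$ covering $X$, the upper metric mean dimension is
$$\umdim(f,X,d)=\limsup_{\epsilon\to0}\limsup_{n\to\infty}\frac{\log r_n(\epsilon)}{n|\log\epsilon|}.$$

For $Z\subset X$, let $\Lambda(Z,s,N,\epsilon)$ be the infimum of $\sum_le^{-sn_l}$ over the countable covers of $Z$ by balls $B_{n_l}(x_l,\epsilon)$ with all $n_l\ge N$. Set
\begin{align*}
h^B_{top}(f,Z,\epsilon)&=\inf\{s>0:\lim_{N\to\infty}\Lambda(Z,s,N,\epsilon)=0\},\\
\bmdim(f,Z,d)&=\liminf_{\epsilon\to0}\frac{h^B_{top}(f,Z,\epsilon)}{|\log\epsilon|}.
\end{align*}
The last quantity is monotone in $Z$ and is at most $\umdim(f,X,d)$.

\subsection{Dimensions of invariant measures}

For $\mu\in M_f(X)$, the rate distortion function $R_\mu(\epsilon)$ is the infimum of $I(\mathbf x;\mathbf v)/n$. Here $I$ is mutual information, $n\ge1$, and $\mathbf x$ and $\mathbf v=(\mathbf v_0,\dots,\mathbf v_{n-1})$ are random variables in $X$ and $X^n$ such that $\mathbf x$ has law $\mu$ and
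\begin{equation}\label{eq:dist}
\E\Big(\frac1n\sum_{i=0}^{n-1}d(f^i\mathbf x,\mathbf v_i)\Big)<\epsilon.
\end{equation}
With $\xi$ ranging over finite Borel partitions, define
$$\rdim(\mu,d)=\liminf_{\epsilon\to0}\frac{R_\mu(\epsilon)}{|\log\epsilon|},\qquad
\mrid(\mu,d)=\liminf_{\epsilon\to0}\frac{\inf_{{\rm diam}(\xi)<\epsilon}h_\mu(f,\xi)}{|\log\epsilon|}.$$
These satisfy
\begin{equation}\label{eq:chain}
\rdim(\mu,d)\le\mrid(\mu,d)\le\umdim(f,X,d).
\end{equation}
For the first inequality, take for $\mathbf v$ the orbit segment of a fixed representative of the atom of $\bigvee_{i<n}f^{-i}\xi$ containing $\mathbf x$. The second is part of the variational principle in \cite{GS21}.

We need two standard facts on mutual information \cite{Gra11}. If $\mathbf y$ and $\mathbf v$ are conditionally independent given $\mathbf x$, then $I(\mathbf y;\mathbf v)\le I(\mathbf x;\mathbf v)$. Also, for every bounded measurable $g$,
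\begin{equation}\label{eq:DV}
I(\mathbf y;\mathbf v)\ge\E g(\mathbf y,\mathbf v)-\log\E'e^{g},
\end{equation}
where $\E'$ is integration against the product of the laws of $\mathbf y$ and $\mathbf v$.

\subsection{Approximation of observables by polyhedra}

For a continuous map $F:X\to\R^m$, write
$$F_n=(F,F\circ f,\dots,F\circ f^{n-1}):X\to\R^{mn}.$$

\begin{defn}
For $\delta>0$, let $W_n(F,\delta)$ be the least $\ell\ge0$ for which there is a continuous $G:X\to\R^{mn}$ with $\|G-F_n\|<\delta$ whose image lies in a finite union of affine subspaces of dimension at most $\ell$.
\end{defn}

If $G$ approximates $F_n$ and $G'$ approximates $F_{n'}$, then $(G,G'\circ f^n)$ approximates $F_{n+n'}$. So $W_n(F,\delta)$ is subadditive in $n$, and we may put
$$w(F,\delta)=\lim_{n\to\infty}\frac{W_n(F,\delta)}n=\inf_{n\ge1}\frac{W_n(F,\delta)}n,\qquad D(F)=\sup_{\delta>0}w(F,\delta).$$
Note that $D(F)\le m$, even if $\mdim(X,f)=\infty$. For $c>0$ we have $w(cF,c\delta)=w(F,\delta)$, and hence $D(cF)=D(F)$.

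\begin{lem}\label{lem:obs}
If $r<\mdim(X,f)$, then $D(F)>r$ for some continuous $F:X\to\R^m$.
\end{lem}

\begin{proof}
Choose $\epsilon$ with $\lim_n\frac1n{\rm Widim}_\epsilon(X,d_n)>r$. Take an $\frac\epsilon8$-dense set $\{x_1,\dots,x_m\}$ and let $F(x)=(d(x,x_j))_{j=1}^m$. By the triangle inequality, $\|F(x)-F(y)\|<\frac\epsilon4$ implies $d(x,y)<\frac\epsilon2$. So if $\|G-F_n\|<\frac\epsilon8$, the fibres of $G$ have $d_n$-diameter at most $\frac\epsilon2$. A finite union of affine subspaces meets a large cube in a compact polyhedron. Therefore ${\rm Widim}_\epsilon(X,d_n)\le W_n(F,\frac\epsilon8)$, and $w(F,\frac\epsilon8)>r$.
\end{proof}

\begin{lem}\label{lem:grid}
Let $H:X\to\R^N$ be continuous and let $\ell\ge0$ be an integer. Suppose that for every $x$ at most $\ell$ coordinates of $H(x)$ are integers.
\begin{itemize}
\item[(1)] There is $\eta\in(0,\frac12)$ such that for every $x$ at most $\ell$ coordinates $t$ of $H(x)$ satisfy $|t|_\T\le\eta$.
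\item[(2)] There is a continuous $G$ with $\|G-H\|\le\frac12$ whose image lies in a finite union of affine subspaces of dimension at most $\ell$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume $\ell<N$. The $(\ell+1)$-st smallest of the numbers $|H_i(x)|_\T$ is a continuous positive function of $x$. Compactness gives (1).

Let $g:\R\to\R$ be the continuous function that equals $k+\frac12$ on $[k+\eta,k+1-\eta]$ and is affine on $[k-\eta,k+\eta]$, for each $k\in\Z$. Then $|g(t)-t|\le\frac12$. Put $G=(g\circ H_i)_{i=1}^N$. This map is bounded, and at each point all but at most $\ell$ of its coordinates lie in $\Z+\frac12$. This gives (2).
\end{proof}

\section{Proofs of main results}\label{sec:proof}

\subsection{A substitute for specification}

The next proposition is the only place where mean dimension enters. We identify $\Z_p=\Z/p\Z$ with $\{0,\dots,p-1\}$.

\begin{prop}\label{prop:key}
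Let $0\le r<\mdim(X,f)$ and $0<\gamma<1$. There are numbers $a,b$ with $r<a<b<(1+\gamma)a$, a number $\eta\in(0,\frac12)$, an integer $m$, a prime $p$, and Lipschitz functions $\psi_{k,j}:X\to\R$ $(k\in\Z_p,\ 1\le j\le m)$ with the following properties.
\begin{itemize}
\item[{\rm(P1)}] For all $k\in\Z_p$, $n\ge1$ and real numbers $u_{i,j}$, there is $x\in X$ with
$$\#\{(i,j):0\le i<n,\ \psi_{k+i,j}(f^ix)\equiv u_{i,j}\}\ge an.$$
\item[{\rm(P2)}] For all $x\in X$,
$$\#\{(i,j):0\le i<p,\ |\psi_{i,j}(f^ix)|_\T\le\eta\}\le bp.$$
\item[{\rm(P3)}] For all $x\in X$,
$$\#\{(k,j):k\in\Z_p,\ |\psi_{k,j}(x)|_\T\le\eta\}\le ap/2.$$
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{lem:obs} there is $F=(\varphi_1,\dots,\varphi_m)$ with $D:=D(F)>r$. After multiplying $F$ by a large constant, we have
$$a:=w(F,2)>\max\Big\{r,\frac D{1+\gamma}\Big\}.$$
Fix $b$ with $D<b<(1+\gamma)a$, and put $\kappa=\frac a{32m}\le\frac1{32}$. Since $w(F,\kappa)\le D<b$, there is a prime $p\ge4m/a$ with $W_p(F,\kappa)\le bp$. So there is a continuous map $G=(G_{k,j}):X\to\R^{mp}$ with
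$$\|G_{k,j}-\varphi_j\circ f^k\|<\kappa\qquad(0\le k<p,\ 1\le j\le m)$$
whose image lies in a finite union of affine subspaces of dimension at most $bp$.

Let $I$ be a set of more than $bp$ coordinates. The projection of $G(X)$ to $\R^I$ is Lebesgue null, and so is the union of its translates by $\Z^I$. Hence, for almost every $c=(c_{k,j})\in\R^{mp}$, no vector $G(x)-c$ has more than $bp$ integer coordinates. Fix such a $c$ with
$$|c_{k,j}-k/p|<\kappa\quad\text{for all }k,j.$$
By Lemma \ref{lem:grid}(1), there is $\eta\in(0,\kappa)$ such that for every $x$ at most $bp$ coordinates $t$ of $G(x)-c$ satisfy $|t|_\T\le2\eta$. Lipschitz functions are dense in $C(X)$, so we can choose Lipschitz $\psi_{k,j}$ with
$$\|\psi_{k,j}-(G_{k,j}\circ f^{-k}-c_{k,j})\|<\eta\qquad(0\le k<p).$$
Property (P2) is then immediate. Moreover,
\begin{equation}\label{eq:close}
\|\psi_{k,j}+c_{k,j}-\varphi_j\|<2\kappa.
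\end{equation}

If $|\psi_{k,j}(x)|_\T\le\eta$, then \eqref{eq:close} gives $|\varphi_j(x)-k/p|_\T<4\kappa$. For fixed $x$ and $j$ this holds for at most $8\kappa p+1$ values of $k$. Since $m(8\kappa p+1)\le ap/2$, we get (P3).

For (P1), choose $v_{i,j}\in[-\frac12,\frac12]$ with $v_{i,j}\equiv u_{i,j}+c_{k+i,j}$. Define $H:X\to\R^{mn}$ by
$$H_{i,j}(x)=\psi_{k+i,j}(f^ix)+c_{k+i,j}-v_{i,j}.$$
Then $H_{i,j}(x)\in\Z$ exactly when $\psi_{k+i,j}(f^ix)\equiv u_{i,j}$, and $\|H-F_n\|<1$ by \eqref{eq:close}. Let $\ell$ be the largest number of integer coordinates of a vector $H(x)$. Lemma \ref{lem:grid}(2) shows that $W_n(F,2)\le\ell$. As $W_n(F,2)\ge nw(F,2)=an$, this proves (P1).
\end{proof}

Until the end of Section \ref{sec:proof}, fix $0\le r<\mdim(X,f)$ and the data of Proposition \ref{prop:key} for $\gamma=\frac12$. In particular, $b<2a$.

\subsection{Construction of the measures and the factor map}

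{\bf Step 1. Encode $\Sigma$ in the interval $[0,\eta]$.}

Let $\Omega=\{0,1\}^\N$, with the fair coin measure $\beta$. The variable $\omega\in\Omega$ below is a noise that will supply the dimension estimates.

\begin{lem}\label{lem:code}
There is a continuous injection $e:\Sigma\times\Omega\to[0,\eta]$ such that, for each $\theta\in(0,1)$ and some constant $C_\theta$,
\begin{equation}\label{eq:frost}
\beta\{\omega:|e(z,\omega)-t|_\T\le\delta\}\le C_\theta\delta^\theta\qquad(z\in\Sigma,\ t\in\R,\ \delta>0).
\end{equation}
\end{lem}

\begin{proof}
Identify $\Sigma$ with $\{0,1\}^\N$ by a homeomorphism $z\mapsto(z_l)_{l\ge1}$. Define $e(z,\omega)/\eta$ by its binary digits. The digit in place $(2l-1)^2$ is $0$, the digit in place $(2l)^2$ is $z_l$, and the remaining places carry the digits of $\omega$ in order. These expansions have infinitely many zeros, so $e$ is injective. It is clearly continuous.

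For fixed $z$, the number $e(z,\omega)/\eta$ lies in a given half-open dyadic interval of length $2^{-n}$ with probability at most $2^{-n+\sqrt n}$. An interval of length at most $2^{-n}$ meets at most two such intervals. This gives \eqref{eq:frost}.
\end{proof}

The compact sets $E_z=e(\{z\}\times\Omega)\subset[0,\eta]$, $z\in\Sigma$, are pairwise disjoint modulo $\Z$.

\medskip
{\bf Step 2. Construct the joinings.}

Consider the system
$$Y=\Z_p\times\Sigma\times(\Omega^m)^\Z,\qquad S\big(k,z,(\omega_{i,j})\big)=\big(k+1,\sigma z,(\omega_{i+1,j})\big).$$
Let $\mathbb P$ be the measure on $(\Omega^m)^\Z$ under which the $\omega_{i,j}$ are independent with law $\beta$. For $x\in X$ and $y=(k,z,\omega)\in Y$, put
$$J_n(x,y)=\#\{(i,j):0\le i<n,\ \psi_{k+i,j}(f^ix)\equiv e(\sigma^iz,\omega_{i,j})\}.$$
Then $J_n$ is the $n$-th Birkhoff sum of $J_1$ under $f\times S$. The function $J_1$ is a sum of indicators of closed sets, so it is upper semi-continuous.

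\begin{defn}
An ergodic measure $\lambda$ of $(X\times Y,f\times S)$ is \emph{admissible} if $\int J_1\,d\lambda\ge a$ and its marginal on $Y$ has the form $\nu'\times\mathbb P$ for a measure $\nu'$ on $\Z_p\times\Sigma$. We denote by $\mathcal M\subset M_f^e(X)$ the set of marginals on $X$ of admissible measures.
\end{defn}

\begin{lem}\label{lem:join}
Every $\nu\in M_\sigma^e(\Sigma)$ is the marginal on $\Sigma$ of an admissible measure.
\end{lem}

\begin{proof}
Let $\nu'$ be an ergodic measure on $\Z_p\times\Sigma$ projecting to $\nu$. Since $\mathbb P$ is mixing, $\tau=\nu'\times\mathbb P$ is ergodic. Take a generic point $y$ of $\tau$. By (P1), for each $n$ there is $x_n\in X$ with $J_n(x_n,y)\ge an$. Let $\lambda_0$ be a weak$^*$ limit point of
$$\frac1n\sum_{i=0}^{n-1}\delta_{(f^ix_n,S^iy)}.$$
It is invariant and projects to $\tau$. By upper semi-continuity, $\int J_1\,d\lambda_0\ge a$. As $\tau$ is ergodic, almost every ergodic component of $\lambda_0$ projects to $\tau$. The components $\lambda$ with $\int J_1\,d\lambda\ge a$ form a set of positive measure, so one of them is admissible.
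\end{proof}

{\bf Step 3. Recover $z$ from $x$ and $k$.}

Let $\mathcal R$ be the set of $(x,k,z)\in X\times\Z_p\times\Sigma$ such that
$$\liminf_{n\to\infty}\frac1n\#\{(i,j):0\le i<n,\ \psi_{k+i,j}(f^ix)\in E_{\sigma^iz}+\Z\}\ge a.$$
This is a Borel set, and $(x,k,z)\in\mathcal R$ if and only if $(fx,k+1,\sigma z)\in\mathcal R$. By the ergodic theorem,
\begin{equation}\label{eq:ae}
(x,k,z)\in\mathcal R\quad\lambda\text{-almost surely, for every admissible }\lambda.
\end{equation}
Put
$$A(x)=\{k\in\Z_p:(x,k,z)\in\mathcal R\text{ for some }z\},$$
so that $A(fx)=A(x)+1$.

\begin{lem}\label{lem:unique}
Let $x\in X$.
\begin{itemize}
\item[(1)] For each $k\in A(x)$ there is exactly one $z=z(x,k)$ with $(x,k,z)\in\mathcal R$.
\item[(2)] $A(x)\ne\Z_p$.
\end{itemize}
\end{lem}

\begin{proof}
Write
$$V_n(k)=\#\{(i,j):0\le i<n,\ |\psi_{k+i,j}(f^ix)|_\T\le\eta\}.$$

(1) Cover $\{0,\dots,n-1\}$ by at most $n/p+2$ intervals of length $p$, each starting at a time $i$ with $k+i=0$ in $\Z_p$. Applying (P2) to each gives $V_n(k)\le b(n+2p)$. Suppose that $(x,k,z)$ and $(x,k,z')$ lie in $\mathcal R$ with $z\ne z'$. For every $i$, the sets $E_{\sigma^iz}$ and $E_{\sigma^iz'}$ lie in $[0,\eta]$ and are disjoint modulo $\Z$. Hence $\liminf_nV_n(k)/n\ge2a>b$, a contradiction.

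(2) Applying (P3) at the points $f^ix$ gives $\sum_{k\in\Z_p}V_n(k)\le apn/2$. On the other hand, $\liminf_nV_n(k)/n\ge a$ for each $k\in A(x)$. So $\#A(x)\le p/2$.
\end{proof}

By part (1), the projection of $\mathcal R$ to $X\times\Z_p$ is injective. The Lusin--Souslin theorem \cite[Theorem 15.1]{Kec95} shows that the maps $x\mapsto A(x)$ and $(x,k)\mapsto z(x,k)$ are Borel.

\medskip
{\bf Step 4. Recover $k$ from $x$.}

Since $p$ is prime, $\Z_p$ acts freely by translation on the family of its non-empty proper subsets. Choosing one subset from each orbit, we obtain a map $s$ from this family to $\Z_p$ such that $s(A+1)=s(A)+1$.

Let $z_*$ be a fixed point of $\sigma$. For $q\in\Z_p$, define $\pi_q:X\to\Sigma$ by
$$\pi_q(x)=\begin{cases}
z\big(x,s(A(x))+q\big)&\text{if }A(x)\ne\emptyset\text{ and }s(A(x))+q\in A(x),\\
z_*&\text{otherwise.}
\end{cases}$$
This makes sense by Lemma \ref{lem:unique}. The first case defines an $f$-invariant Borel set, and $z(fx,k+1)=\sigma z(x,k)$. So $\pi_q$ is Borel and $\pi_q\circ f=\sigma\circ\pi_q$.

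\begin{lem}\label{lem:factor}
For every $\nu\in M_\sigma^e(\Sigma)$ there are $\mu\in\mathcal M$ and $q\in\Z_p$ with $(\pi_q)_*\mu=\nu$.
\end{lem}

\begin{proof}
Let $\lambda$ be given by Lemma \ref{lem:join}, and let $\mu$ be its marginal on $X$. By \eqref{eq:ae}, almost surely $k\in A(x)$ and $z=z(x,k)$. The function $k-s(A(x))$ is invariant under $f\times S$. Since $\lambda$ is ergodic, it equals a constant $q$ almost surely. Thus $z=\pi_q(x)$ almost surely, and $(\pi_q)_*\mu=\nu$.
\end{proof}

{\bf Step 5. Pass to a single map.}

\begin{prop}\label{prop:pi}
There is a Borel map $\pi:X\to\Sigma$ with $\pi\circ f=\sigma\circ\pi$ and $\pi_*\mathcal M=M_\sigma^e(\Sigma)$.
\end{prop}

\begin{proof}
A Cantor set is homeomorphic to its $p$-th power, so $(\Sigma,\sigma)$ is conjugate to the product of $p$ copies of itself. Let $\rho_q:\Sigma\to\Sigma$, $q\in\Z_p$, be the corresponding coordinate maps. We claim that one of the maps $\rho_q\circ\pi_q$ has the required property.

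Otherwise, for each $q$ there is an ergodic $\nu_q\notin(\rho_q\circ\pi_q)_*\mathcal M$. An ergodic joining of the measures $\nu_q$ gives $\nu\in M_\sigma^e(\Sigma)$ with $(\rho_q)_*\nu=\nu_q$ for all $q$. By Lemma \ref{lem:factor}, $\nu=(\pi_q)_*\mu$ for some $q$ and some $\mu\in\mathcal M$. Then $\nu_q=(\rho_q\circ\pi_q)_*\mu$, a contradiction.
\end{proof}

\subsection{Lower bounds for the dimensions}

Let $\lambda$ be admissible, with marginals $\mu$ on $X$ and $\tau$ on $Y$. Let $L\ge1$ be a Lipschitz constant for all the $\psi_{k,j}$. For $y=(k,z,\omega)\in Y$, $v=(v_i)\in X^n$ and $\delta>0$, put
$$N_\delta(y,v)=\#\{(i,j):0\le i<n,\ |\psi_{k+i,j}(v_i)-e(\sigma^iz,\omega_{i,j})|_\T\le L\delta\}.$$
For every $x\in X$ we have
\begin{equation}\label{eq:NJ}
N_\delta(y,v)\ge J_n(x,y)-m\,\#\{0\le i<n:d(f^ix,v_i)>\delta\}.
\end{equation}

Fix $\theta\in(0,1)$ and put $h(\delta)=-\log\big(C_\theta(L\delta)^\theta\big)$. Thus $h(\delta)/|\log\delta|\to\theta$ as $\delta\to0$. We consider only $\delta$ so small that $h(\delta)>0$. Fix $v$ and condition on $(k,z)$. Under $\tau$, the $mn$ events counted by $N_\delta$ are then independent, and each has probability at most $e^{-h(\delta)}$ by \eqref{eq:frost}. Therefore
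\begin{equation}\label{eq:mgf}
\int\exp\big(h(\delta)N_\delta(y,v)\big)\,d\tau(y)\le2^{mn}\qquad\text{for all }v\in X^n.
\end{equation}

\subsubsection{Lower bound of $\bmdim(f,G_\mu,d)$}

\begin{lem}\label{lem:bowen}
Every $\mu\in\mathcal M$ satisfies $\bmdim(f,G_\mu,d)\ge a$.
\end{lem}

\begin{proof}
Fix $t\in(0,a)$. Since $\mu(G_\mu)=1$, the ergodic theorem shows that for all large $N$ the set
$$\Gamma_N=\{(x,y):x\in G_\mu,\ J_n(x,y)\ge tn\text{ for all }n\ge N\}$$
has $\lambda$-measure at least $\frac12$.

Consider a ball $B=B_n(x_0,\epsilon)$ with $n\ge N$, and let $v=(f^ix_0)_{i<n}$. If $(x,y)\in\Gamma_N$ and $x\in B$, then $N_\epsilon(y,v)\ge tn$ by \eqref{eq:NJ}. By \eqref{eq:mgf} and Markov's inequality,
$$\lambda\big(\Gamma_N\cap(B\times Y)\big)\le e^{-ns_\epsilon},\qquad\text{where }s_\epsilon=t\,h(\epsilon)-m\log2.$$
Summing over a cover of $G_\mu$ gives $\Lambda(G_\mu,s_\epsilon,N,\epsilon)\ge\frac12$. Hence $h^B_{top}(f,G_\mu,\epsilon)\ge s_\epsilon$ for all small $\epsilon$, and $\bmdim(f,G_\mu,d)\ge t\theta$. Let $t\to a$ and $\theta\to1$.
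\end{proof}

\subsubsection{Lower bound of $\rdim(\mu,d)$}

\begin{lem}\label{lem:rd}
Every $\mu\in\mathcal M$ satisfies $\rdim(\mu,d)\ge a$.
\end{lem}

\begin{proof}
Let $\mathbf x$ have law $\mu$ and let $\mathbf v$ satisfy \eqref{eq:dist}. Enlarge the probability space by a variable $\mathbf y$ so that $(\mathbf x,\mathbf y)$ has law $\lambda$, and $\mathbf y$ is conditionally independent of $\mathbf v$ given $\mathbf x$.

Fix $t\in(0,a/m)$ and put $\delta=\epsilon/t$. By \eqref{eq:dist}, the expected number of $i<n$ with $d(f^i\mathbf x,\mathbf v_i)>\delta$ is at most $tn$. So \eqref{eq:NJ} gives $\E N_\delta(\mathbf y,\mathbf v)\ge(a-mt)n$. Apply \eqref{eq:DV} to $g=h(\delta)N_\delta$ and use \eqref{eq:mgf}. We obtain
$$I(\mathbf x;\mathbf v)\ge I(\mathbf y;\mathbf v)\ge(a-mt)n\,h(\delta)-mn\log2.$$
Thus $R_\mu(\epsilon)\ge(a-mt)h(\epsilon/t)-m\log2$ for all small $\epsilon$, and $\rdim(\mu,d)\ge(a-mt)\theta$. Let $t\to0$ and $\theta\to1$.
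\end{proof}

\subsection{Proofs of Theorems \ref{thm:univ}, \ref{thm:dim} and \ref{thm:dvp}}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Combine Proposition \ref{prop:pi} with Lemmas \ref{lem:bowen} and \ref{lem:rd}, inequality \eqref{eq:chain}, and $a>r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Let $T$ be an ergodic system on a standard Borel space $Z$, and let $\iota:Z\to\{0,1\}^\N$ be a Borel injection. The map $z\mapsto(\iota(T^iz))_{i\in\Z}$ is an isomorphism onto $(\Sigma,\nu,\sigma)$ for some ergodic $\nu$. Apply Theorem \ref{thm:dim} with $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dvp}]
The first inequality is trivial if $\mdim(X,f)=0$, and otherwise follows from Theorem \ref{thm:dim}. The second follows from \eqref{eq:chain} and $\bmdim(f,G_\mu,d)\le\umdim(f,X,d)$.

By \cite[Theorem 3.12]{LT19}, a system with the marker property has a compatible metric $d'$ with $\umdim(f,X,d')=\mdim(X,f)$. For this metric both inequalities are equalities.
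\end{proof}

The marker property was used only to obtain $d'$. Gutman, Pessil and Wang \cite{GPW26} construct such a metric whenever the mean dimension equals Meyerovitch's dynamical dimension, so the formula holds for those systems as well.

\section{Applications of main results}\label{sec:app}

\subsection{Systems of zero mean dimension}

\begin{proof}[Proof of Corollary \ref{cor:zero}]
Suppose that $\mdim(X,f)>0$. We show that all three conditions fail.

(1) A number $\alpha$ of modulus one is an eigenvalue of the ergodic rotation by $\alpha$ on the closed group it generates. By Theorem \ref{thm:univ}, this rotation is a factor of an ergodic measure on $X$, and eigenfunctions lift to extensions.

(2) An ergodic system has countably many eigenvalues. By (1), at least $2^{\aleph_0}$ isomorphism classes must occur.

(3) Take a non-trivial weakly mixing system of zero entropy. It is a factor of some ergodic measure on $X$, and hence of the Pinsker factor of that measure. A system with discrete spectrum has no such factor.
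\end{proof}

An infinite minimal system of mean dimension zero has the small boundary property and embeds in the shift on $[0,1]^\Z$ \cite[Theorems 6.2 and 5.1]{Lin99}. Its crossed product absorbs the Jiang--Su algebra \cite{EN17}. Theorem \ref{thm:univ} therefore gives the following.

\begin{cro}
Let $(X,d,f)$ be an infinite minimal TDS. Suppose that some ergodic system is not a factor of any ergodic measure on $X$. Then $(X,f)$ has the small boundary property, it embeds in the shift on $[0,1]^\Z$, and $C(X)\rtimes\Z$ is $\mathcal Z$-stable.
\end{cro}

Theorem \ref{thm:univ} has no literal converse, since $(\Sigma,\sigma)$ is weakly universal and has mean dimension zero. It does have one in terms of inverse limits.

\begin{thm}
A TDS with the marker property has mean dimension zero if and only if it is an inverse limit of systems that are not weakly universal.
\end{thm}

\begin{proof}
A system with the marker property and mean dimension zero is an inverse limit of systems of finite entropy \cite[Theorem 1.3]{GLT16}. These have no measurable factors of infinite entropy, so they are not weakly universal.

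Conversely, suppose that $X$ is an inverse limit of systems that are not weakly universal. Each of them has mean dimension zero by Theorem \ref{thm:univ}. Given $\epsilon>0$, the projection to some term $(X',d')$ has fibres of diameter less than $\epsilon/2$. By compactness there is $\epsilon'>0$ such that points with $\epsilon'$-close images are $\epsilon/2$-close. Then ${\rm Widim}_\epsilon(X,d_n)\le{\rm Widim}_{\epsilon'}(X',d'_n)=o(n)$.
\end{proof}

\subsection{Level sets without specification}

For $\varphi\in C(X)$ and $\alpha\in\R$, let
$$K_\alpha(\varphi)=\Big\{x\in X:\lim_{n\to\infty}\frac1n\sum_{i=0}^{n-1}\varphi(f^ix)=\alpha\Big\}.$$
The metric mean dimensions of these sets are known under specification; see \cite{JLY24} and the references there. Infinite entropy alone allows each $\varphi$ to have only one non-empty level set, as uniquely ergodic systems show. Positive mean dimension forces many large ones.

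\begin{thm}
Let $(X,d,f)$ have positive mean dimension. There is a residual set of $\varphi\in C(X)$ such that, for every $r<\mdim(X,f)$, the set
$$\{\alpha\in\R:\bmdim(f,K_\alpha(\varphi),d)>r\}$$
contains a Cantor set.
\end{thm}

\begin{proof}
By taking a countable intersection, it suffices to treat one $r\ge0$. Let $\mathcal M$ be as in Section \ref{sec:proof}. Ergodicity is a $G_\delta$ condition on invariant measures, and the other two conditions for admissibility are closed. So $\mathcal M$ is analytic. It is uncountable by Proposition \ref{prop:pi}, and hence contains a Cantor set $\mathcal C$ \cite[Theorem 29.1]{Kec95}.

Let $U\subset\mathcal C$ be non-empty and clopen. The functions $\varphi$ for which $\mu\mapsto\int\varphi\,d\mu$ is constant on $U$ form a proper closed subspace of $C(X)$. Let $\varphi$ lie outside these countably many subspaces. Then $\{\int\varphi\,d\mu:\mu\in\mathcal C\}$ is compact and has no isolated point, so it contains a Cantor set. For $\mu\in\mathcal C$ and $\alpha=\int\varphi\,d\mu$ we have $G_\mu\subset K_\alpha(\varphi)$. Now apply Lemma \ref{lem:bowen}.
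\end{proof}

\subsection{Following arbitrary itineraries}

Proposition \ref{prop:key} also has a purely topological consequence, which resembles specification with a small proportion of mistakes.

\begin{thm}
Let $(X,d,f)$ have positive mean dimension and let $0<\gamma<\frac12$. There are $p\ge1$ and pairwise disjoint closed sets $Z_t\subset X$, $t\in[0,1]$, with the following property. For every $n$ and all $t_0,\dots,t_{n-1}\in[0,1]$, some $x\in X$ satisfies $f^{lp}x\in Z_{t_l}$ for at least $(1-2\gamma)n$ indices $l$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:key} with $r=0$. Let $Z_t$ be the set of $x$ such that $\psi_{i,j}(f^ix)\equiv\eta t$ for more than $bp/2$ pairs $(i,j)$ with $0\le i<p$. These sets are closed, and they are pairwise disjoint by (P2).

Apply (P1) with $k=0$, length $np$, and $u_{i,j}=\eta t_l$ for $lp\le i<(l+1)p$. For the resulting point $x$, let $n'$ be the number of $l<n$ with $f^{lp}x\notin Z_{t_l}$. By (P2),
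$$anp\le(n-n')bp+n'bp/2.$$
Hence $n'\le2(1-a/b)n\le2\gamma n$.
\end{proof}

\subsection{Sharpness of the main results}

\begin{exa}
In Theorem \ref{thm:univ}, factors cannot be replaced by isomorphic copies. The product of the shift on $[0,1]^\Z$ with an irrational rotation has mean dimension one. Each of its invariant measures has the rotation as a factor, so none is weakly mixing.
\end{exa}

\begin{exa}
Positive mean dimension cannot be weakened to infinite entropy. By Jewett's theorem \cite{Jew70}, the Bernoulli shift of infinite entropy has a uniquely ergodic model. This model has infinite topological entropy, and its only invariant measure has no non-trivial factor of zero entropy.
\end{exa}

\begin{exa}
In Theorem \ref{thm:dim}, mean dimension cannot be replaced by metric mean dimension, even under specification. Consider the full shift over $\{0\}\cup\{1/n:n\ge1\}$ with $d(x,y)=\sum_{i\in\Z}2^{-|i|}|x_i-y_i|$. It has metric mean dimension $\frac12$, while every invariant measure has rate distortion dimension zero \cite[Section VIII]{LT18}.
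\end{exa}

Step 4 of the construction uses the quotients of $\Z$ of large prime order. We do not know whether Theorem \ref{thm:univ} holds for all infinite amenable groups without non-trivial finite normal subgroups.

\end{document}
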